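\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\del}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\kap}{\kappa}
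\newcommand{\Lam}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Components of spaces of isoperiodic forms]{Connected components of spaces of isoperiodic forms in a stratum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cC$ be any component of a stratum of holomorphic $1$-forms of genus $g\geq 3$ with at least two zeros. We count the connected components of the space of forms in $\cC$ with given periods $\phi$ whenever the kernel of $\phi$ is isotropic, in particular whenever the periods satisfy no rational relation. No forms are excluded from the count. For strata with a simple zero, we give a necessary and sufficient condition for connectivity that applies to every $\phi$ with non-discrete periods.
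\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\cM_g(\kap)$ be the moduli space of holomorphic $1$-forms of genus $g$ with zeros of orders $\kap=(m_1,\dots,m_n)$. When $n\geq2$, the zeros can move relative to one another while all integrals over closed loops stay fixed. These motions trace out the leaves of the absolute period foliation.

This paper asks when the periods determine the leaf. Winsor \cite{W1} proved that they do in connected strata, provided that they satisfy no rational relation and that no two incommensurable periods are parallel. We remove the second hypothesis, weaken the first, and treat all stratum components. When there is a simple zero, we find the exact condition among all non-discrete periods. \\

\paragraph{\bf Absolute periods.} Let $H=H_1(S_g;\Z)$, where $S_g$ is the closed oriented surface of genus $g$. A class $\phi\in\Hom(H,\C)$ has group of periods $\Per(\phi)=\phi(H)$. It is \emph{positive} if
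\[
\Area(\phi)=\sum_{j=1}^g\im\big(\overline{\phi(a_j)}\phi(b_j)\big)>0
\]
for a symplectic basis $\{a_j,b_j\}$. For a component $\cC$ of $\Om\cM_g(\kap)$, let $\cC(\phi)$ be the set of forms in $\cC$ whose cohomology class is $\phi$ for some marking. As in \cite{W1}, its \emph{components} are the leaves that it contains. Let $\Gam_\cC\subset\Sp(H)$ be the monodromy group of $\cC$. \\

\paragraph{\bf Main results.} Throughout, $g\geq3$ and $n\geq2$, and $\cC$ is an arbitrary component of $\Om\cM_g(\kap)$.

\begin{thm}\label{thm:main}
Let $\phi$ be a positive class satisfying one of the following.
\begin{enumerate}
\item The intersection form vanishes on $\ker\phi$.
\item We have $\kap\neq(g-1,g-1)$, the rank of $\Per(\phi)$ exceeds $2\lceil g/2\rceil$, and the lines through $0$ that contain two incommensurable periods are not dense among all such lines.
\end{enumerate}
Then the components of $\cC(\phi)$ are in bijection with the orbits of $\Gam_\cC$ on $\Sp(H)\cdot\phi$. In particular, $\cC(\phi)$ is connected if $\cC$ is neither a spin component nor hyperelliptic.
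\end{thm}

\begin{cor}\label{cor:count}
If $\phi$ is positive and $\Per(\phi)\cong\Z^{2g}$, then the number of components of $\cC(\phi)$ is
\[
\begin{cases}
2^{g-1}(2^g-1) & \text{if $\cC$ is a nonhyperelliptic odd component,}\\
2^{g-1}(2^g+1) & \text{if $\cC$ is a nonhyperelliptic even component,}\\
|\Sp(2g,\mathbb F_2)|/(2g+2)! & \text{if $\cC$ is hyperelliptic,}\\
1 & \text{otherwise.}
\end{cases}
\]
\end{cor}

This contains Theorems 1.1, 1.3 and 1.6 of \cite{W1}. A form $(X,\om)$ is a \emph{cover} if $\om$ is pulled back by a holomorphic map of degree at least $2$.

\begin{thm}\label{thm:simple}
Suppose that $1\in\kap$, so that $\cC=\Om\cM_g(\kap)$. Let $\phi$ be positive with $\Per(\phi)$ not discrete. All forms in $\cC(\phi)$ that are not covers lie on one leaf. Moreover, $\cC(\phi)$ is disconnected if and only if there are integers $d,h\geq2$ such that
\begin{enumerate}
\item $d$ divides $m_j+1$ whenever $m_j\geq d$, and $\sum_{m_j\geq d}\big(\frac{m_j+1}{d}-1\big)=2h-2$;
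\item $\phi$ factors through a surjection $H\to H_1(S_h;\Z)$ whose transpose multiplies the cup product by $d$.
\end{enumerate}
In particular, $\cC(\phi)$ is connected if $\Per(\phi)$ has rank greater than $g$, or if every $m_j+1$ is prime.
\end{thm}

Call a leaf $L\subset\cC$ \emph{generic} if $\GL^+(2,\R)\cdot L$ is dense in $\cC$, and \emph{exceptional} otherwise. Both theorems come from determining the exceptional leaves, once the generic ones have been counted. That preliminary count is the following statement, which answers Question 1.10 of \cite{W1}.

\begin{thm}\label{thm:generic}
Let $\widetilde\cC$ be a connected component of the space of homologically marked forms in $\cC$. For every positive $\phi$ with non-discrete periods, exactly one leaf in $\widetilde\cC$ with periods $\phi$ lies over a generic leaf.
\end{thm}

\begin{cor}\label{cor:dense}
Let $(X,\om)\in\cC$ have periods dense in $\C$. Suppose that its class satisfies (1) or (2) of Theorem \ref{thm:main}, or that $1\in\kap$ and $(X,\om)$ is not a cover. Then its leaf is dense among the forms in $\cC$ of the same area.
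\end{cor}

\paragraph{\bf Sharpness and an open question.} The disconnected spaces in $\Om\cM_g(2g-3,1)$ of \cite[Theorem 1.5]{W1} can be chosen with periods of rank $g$ and no incommensurable parallel periods. So the rank bounds in Theorems \ref{thm:main}(2) and \ref{thm:simple} are optimal for even $g$. Holonomy double covers of genus-one quadratic differentials of type $(2g-2,-1^{2g-2})$ fill out a union of exceptional leaves in $\Om\cM_g(g-1,g-1)$. Their kernels typically have rank $2$, so hypothesis (1) cannot be relaxed to allow a symplectic plane in the kernel.

We do not classify exceptional leaves for arbitrary periods in strata without a simple zero, and we do not treat discrete periods.

\begin{ques}
Does every exceptional leaf with non-discrete periods consist of covers, or else of forms with two zeros exchanged by an involution that negates the form?
\end{ques}

\paragraph{\bf Methods.} To prove Theorem \ref{thm:generic}, we attach two thin cylinders to a form of genus $g-2$. Dragging their ends along loops in a leaf realizes a lattice in a unipotent subgroup of $\Sp(H)$ by isoperiodic paths. This singles out a leaf for each suitable pair of homology classes, and an arithmetic argument shows that the leaf does not depend on the pair. The argument is the same in all components.

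An exceptional leaf lies in a proper invariant subvariety that is a union of leaves. Over such a subvariety, the Hodge structure splits. Moving a simple zero then forces a covering map. If $\ker\phi$ is isotropic, the subvariety is algebraically primitive. We degenerate the leaf to an algebraic curve of differentials on $\mathbb P^1$ and compare two descriptions of the cross-ratios of their poles, one at the punctures of the curve and one where the zeros collide. The descriptions are incompatible when $g\geq3$. \\

\paragraph{\bf Notes and references.} Connectivity in the full Hodge bundle is due to McMullen \cite{McM2} in genus $2$ and $3$ and to Calsamiglia, Deroin and Francaviglia \cite{CDF} in general. The passage from connectivity to dynamics is their transfer principle. Besides \cite{W1}, the closest work is Winsor's recent paper \cite{W2}. It classifies leaf closures outside a subvariety of high codimension, in the components that are neither spin nor hyperelliptic. It does not count leaves, and the subvariety is not determined there. The idea of realizing unipotent elements of $\Sp(H)$ along leaves appears in \cite{W2}, and the idea of labelling leaves by periods of handles comes from \cite{W1}. Ergodicity of real Rel flows is studied in \cite{CW}.

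Special cases of our Proposition \ref{prop:prim} follow from work of Apisa \cite{Api} on hyperelliptic components, of Ygouf \cite{Ygo} in genus $3$, and of Apisa and Wright \cite{AW2} on quadratic fields. Our use of cross-ratios is modelled on Bainbridge and M\"oller \cite{BM}, and the curves in that proof are of the kind studied in \cite{CGPT}. Yang \cite{Yan} uses the first-order version of identity \eqref{eq:cup} below to bound the rank of invariant subvarieties. Part (2) of Theorem \ref{thm:main} relies on the high rank theorem of \cite{AW1}.

\section{Leaves and invariant subvarieties}\label{sec:leaves}

We fix notation, list the results that we quote, and produce loops in leaves. Write $G=\GL^+(2,\R)$. Let $\cP$ be the space of positive classes, and $\cP'$ the set of those with non-discrete periods. The principal congruence subgroups of $\Sp(H)$ are denoted $\Gam(N)$, and vectors used as subscripts indicate stabilizers. \\

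\paragraph{\bf Marked leaves.} A \emph{marked form} is a form with labelled zeros and a symplectic isomorphism $H\to H_1(X;\Z)$. The period map from marked forms of type $\kap$ to $\cP$ is a submersion, equivariant for $\Sp(H)\times G$. Let $\cL(\kap)$ be the space of connected components of its fibers. The projection $\cL(\kap)\to\cP$ is a local homeomorphism. So two continuous sections agree on an open set, and for a continuous section $s$, the leaf $A^{-1}s(A\phi)$ is a locally constant function of $A\in G$. \\

\paragraph{\bf Splitting zeros.} Replacing $x^m\,dx$ near a zero by $\prod(y-y_i)^{m_i}\,d y$, with $\sum m_i=m$ and the $y_i$ small and distinct, preserves the absolute periods. The resulting forms make up a connected family. Thus, if $\kap$ refines $\kap'$, splitting gives a continuous equivariant map $\cL(\kap')\to\cL(\kap)$ over $\cP$. Every stratum component contains splittings of forms with a single zero \cite[\S5]{KZ}. Splitting off a zero of order $0$ means marking a nearby point. \\

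\paragraph{\bf Quoted results.}
\begin{enumerate}
\item[(A)] A closed $G$-invariant subset of a stratum is a finite union of \emph{invariant subvarieties}, which are locally defined by real linear equations in period coordinates \cite{EMM,Fil}. In particular, a proper one has connected complement in any connected cover of a stratum component.
\item[(B)] Let $\cM$ be an invariant subvariety, and let $V\subset H^1(X)$ be the image of its tangent space. Then $V$ is symplectic, of dimension $2r$, and is defined over a smallest number field $\kk$, which is totally real. There is a flat orthogonal decomposition
\[
H^1(X)=\Big(\bigoplus_{\sigma:\kk\to\R}V^\sigma\Big)\oplus W,
\]
compatible with the Hodge decomposition, in which $W$ is rational \cite{Wr1,Fil}.
\item[(C)] Parallel cylinders are in one \emph{class} if they stay parallel on nearby forms in $\cM$. Shearing or stretching a class stays in $\cM$, and the ratios of circumferences in a class generate $\kk$. Some form in $\cM$ is horizontally periodic with at least $r$ classes \cite{Wr2}.
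\item[(D)] The monodromy group of any stratum component has finite index. For $g\geq3$ and $n\geq2$, the index is the number in Corollary \ref{cor:count} \cite{ACa,Gut}.
\item[(E)] Let $\Gam\subset\Sp(H)$ have finite index. If $\phi\in\cP'$, then $G\Gam\phi$ is dense in $\cP$. If $\Per(\phi)$ is dense, then $\Gam\phi$ is dense among classes of the same area. This follows from \cite{Kap} for $\Gam=\Sp(H)$; see \cite[Proposition 3.10]{CDF}. For normal $\Gam$ the orbit closure then has interior, and Moore's ergodicity theorem gives density.
\item[(F)] Let $\Gam\subset\Sp(2h,\Z)$ have finite index, with $h\geq2$. Then $\Gam$ is a congruence subgroup \cite{BMS}, and for independent vectors $x,y$, the group $\langle\Gam_x,\Gam_y\rangle$ has finite index. Indeed, in an adapted rational basis the two stabilizers meet all but at most one root group nontrivially, commutators supply the last one, and the theorem of Tits \cite{Tit} applies.
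\end{enumerate}

An invariant subvariety is \emph{saturated} if it is a union of leaves, or equivalently if its tangent space is the full preimage of $V$. If $L$ is exceptional, the closure of $G\cdot L$ is a union of leaves, and so is each of its irreducible components. Thus \emph{every exceptional leaf lies in a proper saturated invariant subvariety}. \\

\paragraph{\bf Loops in leaves.} We will present flat surfaces by closed, piecewise smooth, complex $1$-forms on a fixed surface. Adding a closed form that is uniformly small in flat coordinates and vanishes near the zeros gives another flat surface in the same stratum.

Let $(Y,\eta)$ be a marked form with two zeros $P,Q$. Transport around a loop in its marked leaf adds a class $u\in H_1(Y;\Z)$ to the class of a path from $P$ to $Q$. We call $u$ the \emph{displacement} of the loop. By concatenating short paths, we can write the loop as $\eta+df_t$, $0\leq t\leq1$, where $f_0=0$ and each $f_t$ is constant on small discs $D_P,D_Q$ around the zeros. There is a homeomorphism $\Psi$, acting trivially on $H_1(Y)$, with
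\begin{equation}\label{eq:loop}
\Psi^*(\eta+df_1)=\eta .
\end{equation}
It rotates the two discs with finite order. After repeating the loop, it is the identity on them.

\begin{lem}\label{lem:loops}
For each $h\geq1$ there is a dense open $G$-invariant set of $Y\in\Om\cM_h(2h-2)$ with the following property. For all $m,m'\geq0$ with $m+m'=2h-2$, the displacements of loops in the leaf of the $(m',m)$-splitting of $Y$ span $H_1(Y;\Q)$.
\end{lem}

\begin{proof}
Take $m'\geq m$. We first find a loop of nonzero displacement in each component of $\Om\cM_h(m',m)$, by induction on $h$. If $m=0$, move the marked point.

Suppose $m'=m\geq1$. A form with dense $G$-orbit and generic relative periods has two non-homologous saddle connections $\del_1,\del_2$ from $P$ to $Q$, each of which can be collapsed alone. Shrink $\del_i$, turn it through the angle $(2m+1)\pi$, and expand it again. This returns to the same form with the labels exchanged, and transport sends $\del_i$ to $-\del_i$. Doing this for $i=1$ and then $i=2$ gives a loop of displacement $2(\del_2-\del_1)$.

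Suppose $m'>m\geq1$. The component contains connected sums of a torus with forms in a component of $\Om\cM_{h-1}(m'-2,m)$, because such sums preserve spin parity and parity classifies the components \cite{KZ}. A loop in the latter stratum persists when the torus is attached inside $D_P$.

The span of the displacements is constant along leaves and $G$-orbits, and can only grow under small perturbations. So it is locally constant on the open invariant set where its dimension is largest. By (A) it is invariant under monodromy, and by (D) it is all of $H_1(Y;\Q)$ there. Finally, the splittings of an open set of forms with one zero fill an open set, which must meet this dense set.
\end{proof}

We call the forms provided by Lemma \ref{lem:loops} \emph{flexible}.

\section{Pairs of thin cylinders}\label{sec:thin}

In this section we assign a leaf to each class for which two fixed orthogonal homology classes span a parallelogram of small area. Fix a component $\cC_0$ of $\Om\cM_g(2g-2)$, and integers $1\leq m\leq m'$ with $m+m'=2g-2$. Thus $m'\geq2$. Put $h=g-2$ and $M=2g-1$. \\

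\paragraph{\bf Bubbling two handles.} The horizontal rays from a zero cut a neighborhood of it into upper and lower \emph{sectors} of angle $\pi$. Choose one sector of each kind, and a small $z$ with $\re z>0$. Insert a segment of holonomy $z$ at the middle of the boundary of each chosen sector, and join the two segments by a cylinder. This is the surgery of bubbling a handle. It is local, and it commutes with the action of the universal cover of $G$. Every component of a minimal stratum arises in this way. The resulting component depends only on the initial component and on the angle between the sectors \cite[\S\S4--5]{KZ}.

We obtain forms $X\in\cC_0$ by bubbling two cylinders $C_1,C_2$ on a form $Y\in\Om\cM_h(2h-2)$, with all four segments inserted in sectors of $Y$. Two segments may lie side by side in one sector. Number the sectors of $X$ cyclically by $\Z/2M$, with the upper ones even. Let $p_i$ and $q_i$ be the upper and lower sectors that lie in $C_i$. No two of these four \emph{special} sectors are adjacent.

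To see that this is possible, bubble $C_2$ first. The pair of sectors used for $C_1$ can then be rotated into $2h+1$ positions without changing the component. At most two positions use a sector inside $C_2$, and at most two give $q_1=p_2+M$. So a suitable position exists, and for $g\geq4$ we choose one with $q_1\neq p_2+M$.

Let $a_i$ be the class of the core of $C_i$, and $b_i$ the class of a saddle connection crossing $C_i$. Put $z_i=\phi(a_i)$ and $w_i=\phi(b_i)$. We always require
\begin{equation}\label{eq:cone}
|\arg z_1+\pi/4|<\pi/8,\qquad |\arg z_2-\pi/4|<\pi/8,
\end{equation}
but we do not restrict $|z_1|/|z_2|$. The subgroup $H_1(Y;\Z)\subset H$ is the orthogonal complement of the $a_i$ and $b_i$.

A \emph{region} near $Y_0$ is the set $\cR\subset\cP$ of periods of those $X$ for which $Y$ lies in a given small neighborhood of $Y_0$, both $|z_i|$ are below a given small bound, and both cylinders have height above a given bound. Each $\phi\in\cR$ determines $X$. Let $\ell(\phi)\in\cL(m',m)$ be the leaf obtained by splitting its zero. \\

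\paragraph{\bf Separating the ends of the cylinders.} An \emph{arc} is a set $A$ of $2m+1$ consecutive sectors of $X$, beginning and ending with upper ones. Slit $X$ along the $m+1$ upward vertical rays in $A$, up to a fixed small length $\tau$ much larger than the $|z_i|$. Reglue the slits cyclically. The result $X_A\in\ell(\phi)$ has a zero $Q$ of order $m$ at the tips of the slits and a zero $P$ of order $m'$ at their base. An end of $C_i$ is now attached at $Q$ if its special sector lies in $A$, and at $P$ otherwise.

Suppose that $A$ contains $j$ special sectors. Since these are not adjacent and $m'\geq2$, we have $4-j\leq m'$. We also have $j\leq m$, unless $m=1$ and $p_1,p_2\in A$. We discard that arc. The slits meet $m+1-j$ consecutive upper sectors of $Y$. Slitting $Y$ in these sectors gives its splitting $Y_A$ of type $(m'-4+j,\,m-j)$.

When $q_i\in A$, the strip between the two neighboring slits closes up and lengthens $C_i$. When $p_i\in A$, the bottom of $C_i$ opens into a strip. So, away from $P$, $Q$ and the cylinders, $X_A$ differs from $Y_A$ only by strips of width $O(|z_1|+|z_2|)$ along the slits. Consequently, for fixed discs $D_P,D_Q$, there is an embedding of $Y_A\sm(D_P\cup D_Q)$ in $X_A$ under which the two $1$-forms differ uniformly by $O(|z_1|+|z_2|)$. The rest of $X_A$ consists of neighborhoods of $P$ and $Q$ and the two cylinders. Set
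\[
\eps_i(A)=1_A(q_i)-1_A(p_i),\qquad r_A=\eps_1(A)a_1+\eps_2(A)a_2,\qquad K=\Z a_1+\Z a_2 .
\]

\begin{lem}\label{lem:arcs}
The vectors $r_A$ span $K\otimes\Q$, unless $g=3$, $m=2$, and $X$ is a torus with the cylinders glued into two slits placed end to end. In that case they span $\Q(a_1+a_2)$.
\end{lem}

\begin{proof}
If $m=1$, the arc centered at $q_i$ has $r_A=a_i$. Let $m\geq2$. Since $\sum_A\eps_i(A)=-1$, the functions $\eps_1,\eps_2$ are nonzero, and they are dependent only if they are equal. Suppose they are equal. Comparing their jumps as the arc rotates gives an equality of multisets in $\Z/2M$:
\[
\{q_1+m,\ q_2-m,\ p_1-m-1,\ p_2+m+1\}=\{q_1-m,\ q_2+m,\ p_1+m+1,\ p_2-m-1\}.
\]
The special sectors are distinct and not adjacent, so $q_1+m=p_2-m-1$ and $q_1-m=p_2+m+1$. Hence $2m+1=M$ and $q_1=p_2+M$. By our choice of position, $g=3$. Then $Y$ is a torus, and $q_1=p_2+5$ says that the segments occur in the same left-to-right order in its two sectors.
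\end{proof}

\paragraph{\bf Unipotent moves.} Let $U$ be the group of symplectic maps that fix $K$ pointwise and act trivially on $K^\perp/K\cong H_1(Y)$. It is unipotent, and $U(\R)$ has abelianization $K\otimes H_1(Y;\R)$.

\begin{lem}\label{lem:moves}
Let $Y_0$ be flexible. There are a region $\cR$ near $Y_0$ and finitely many elements $\gam$ generating a finite-index subgroup of $U(\Z)$, such that $\ell(\gam\phi)=\gam\ell(\phi)$ whenever $\phi,\gam\phi\in\cR$.
\end{lem}

\begin{proof}
Fix an arc $A$ and a loop of displacement $u$ in the leaf of $((Y_0)_A,\eta)$, presented as in \eqref{eq:loop}. Let $\om$ be the form on $X_A$. If $\cR$ is small enough, $\om-\eta$ is as small as we wish on $Y_A\sm(D_P\cup D_Q)$. Extend $f_t$ to $X_A$ by constants near $P$ and $Q$, and linearly in the height along the middle of each cylinder. If the cylinders are tall enough, $\om+df_t$ is a path in $\ell(\phi)$.

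Extend $\Psi$ by the identity, and let $\gam^{-1}$ be its action on $H$. Then $\gam\in U(\Z)$. Since $\gam b_i\equiv b_i\pm\eps_i(A)u$ modulo $K$, the image of $\gam$ in the abelianization is $\pm r_A\otimes u$. The form
\[
\Psi^*(\om+df_1)=\om+\beta
\]
lies on $\gam\ell(\phi)$. The closed form $\beta$ vanishes near the zeros. It is uniformly small, by \eqref{eq:loop} and because the cylinders are tall.

The class $\gam\phi-\phi$ vanishes on $K$, is $O(|z_1|+|z_2|)$ on a basis of $H_1(Y)$, and is bounded on the $b_i$. So the surface $X_A$ built from $\gam\phi$ can be written as $\om+\beta'$, with $\beta'$ also uniformly small and zero near the zeros. As $\beta$ and $\beta'$ have the same absolute periods, linear interpolation joins the two surfaces within a leaf. Thus $\ell(\gam\phi)=\gam\ell(\phi)$.

In the exceptional case of Lemma \ref{lem:arcs}, $\ell(\phi)$ contains the torus with two disjoint slits. Bring their left endpoints together. After a quarter turn, this is again a torus with two slits placed end to end, now with cores $-a_1$ and $a_2$. The argument above then gives elements with image $\pm(a_2-a_1)\otimes u$.

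By Lemmas \ref{lem:loops} and \ref{lem:arcs}, finitely many of these elements span the abelianization. They generate a subgroup of finite index.
\end{proof}

For $a,b\in H$, define a $G$-invariant function on $\cP$ by
\[
\rho(a,b)=\im\big(\overline{\phi(a)}\phi(b)\big)/\Area(\phi).
\]

\begin{prop}\label{prop:pair}
There are $N\geq1$, $\rho_0>0$, and a continuous section $s$ of $\cL(m',m)$ over $\{0<\rho(a_1,a_2)<\rho_0\}$, equivariant under $G\times\Gam(N)_{a_1,a_2}$. It agrees with $\ell$ on all classes of sufficiently large area in some region.
\end{prop}

\begin{proof}
Take $\cR$ and the group $U_0\subset U(\Z)$ from Lemma \ref{lem:moves}. Let $\cP_\del$ be the set of classes satisfying \eqref{eq:cone} with $|z_i|<\del$ and area greater than $1/\del$. The group $U(\R)$ acts simply transitively on each set $F\subset\cP_\del$ on which $z_1$, $z_2$ and the area are fixed. On $\cR$, a bounded element of $U(\R)$ changes the periods of $Y$ by $O(\del)$ and the $w_i$ by $O(1)$.

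Choose a smaller region $\cR'$, using a relatively compact connected neighborhood of $Y_0$ and a much larger bound on the heights. Then take $\del$ small. For fixed $Y$, the allowed $(w_1,w_2)$ in $F\cap\cR'$ form a nonempty convex set, so $F\cap\cR'$ is connected. It meets every $U_0$-orbit in $F$, because $U_0$ is cocompact in $U(\R)$.

Suppose $\phi,\gam\phi\in F\cap\cR'$ with $\gam\in U_0$. Join them by a path in $F\cap\cR'$. By cocompactness, there is a word for $\gam$ in the generators whose partial products carry $\phi$ to points that differ from points of the path by bounded elements of $U(\R)$. These points lie in $\cR$. So $\ell(\gam\phi)=\gam\ell(\phi)$, and $\ell|_{\cR'}$ extends to a continuous $U_0$-equivariant section $s$ over $\cP_\del$.

Two sections obtained in this way from overlapping neighborhoods of flexible forms agree after $\del$ is decreased. Indeed, both are equivariant under a common lattice in $U(\R)$, whose orbits meet a common region. By (A), the flexible forms are connected in each component of the space of marked forms $Y$ with a chosen sector. So the germ of $s$ as $\del\to0$ is independent of $Y_0$ in that component. The stabilizer of the component in $\Sp(2h,\Z)$ has finite index by (D), and is all of $\SL(2,\Z)$ if $h=1$. It is finitely generated, so it preserves $s$ for small $\del$. By (F), $s$ is then equivariant under some $\Gam(N)_{a_1,a_2}$.

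Finally, a $G$-orbit on which $\rho(a_1,a_2)$ has a small positive value $\rho$ meets $\cP_\del$ in the set defined by \eqref{eq:cone}, $|z_i|<\del$ and $\im(\overline z_1z_2)>\rho/\del$. This set is nonempty and connected. So $s$ extends $G$-equivariantly.
\end{proof}

For $(a,b)=\gam(a_1,a_2)$ with $\gam\in\Gam(N)$, the section $\gam s$ depends only on the pair. We denote it by $s_{a,b}$ or $s_{b,a}$.

\section{Generic leaves}\label{sec:generic}

We now remove the dependence of $s_{a,b}(\phi)$ on $a$ and $b$, and prove Theorem \ref{thm:generic}. \\

\paragraph{\bf Periods of primitive vectors.} The next lemma is a variant of a sieve argument of Erd\H os \cite{Erd}.

\begin{lem}\label{lem:sieve}
Let $E$ be a lattice with a nondegenerate alternating form, and $\Delta\subset\Sp(E)$ a congruence subgroup. Let $\psi:E\to\C$ be a homomorphism such that $\overline{\psi(E)}$ has identity component $\Lam\neq0$, and put $E_0=\psi^{-1}(\Lam)$. Let $x_0\in E_\Q$ be nonzero, and let $\cB$ be a finite union of affine subspaces, none containing $x_0+E_0$. Then the closure of $\psi(\Delta x_0\sm\cB)$ contains $\psi(x_0)+\Lam$. If $\psi$ is real, then $\Delta\psi$ is dense in $\Hom(E,\R)$.
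\end{lem}

\begin{proof}
Scale $x_0$ to be primitive. By strong approximation, $\Delta x_0$ contains every primitive vector congruent to $x_0$ modulo some $D$. Let $O\not\ni0$ be a nonempty open subset of $\psi(x_0)+\Lam$. The group $DE_0$ has dense image in $\Lam$, so it is generated by elements of arbitrarily small image. Hence there is $x_1\in(x_0+DE_0)\sm\cB$ with $\psi(x_1)\in O$.

The rank of $E_0$ exceeds $\dim\Lam$. By the pigeonhole principle, there are primitive $u\in E_0$ with $\psi(u)=0$, or with $|u|$ arbitrarily large and $\psi(u)=O(|u|^{-1/2})$. Then $\psi(x_1+tDu)\in O$ for $0\leq t\leq T$, where $T$ is arbitrary in the first case and comparable to $|u|^{1/2}$ in the second.

Let $q=O(|u|)$ be the divisibility of $x_1\wedge u\neq0$. The vector $x_1+tDu$ is primitive if $t$ avoids one residue class modulo each prime factor of $q$. If $q$ has $\nu$ prime factors, inclusion--exclusion leaves at least $T\varphi(q)/q-2^\nu$ values of $t$, and this tends to infinity. Only boundedly many of them give a vector in $\cB$. This proves the first claim.

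Now let $\psi$ be real and $a$ primitive. By the first claim, $\Delta\psi$ contains functionals $\psi'$ with $\psi'(a)$ nonzero and arbitrarily small. For $u\in a^\perp$ sufficiently divisible, $\Delta$ contains
\begin{equation}\label{eq:heis}
T_u(x)=x+(x\cdot u)a+(x\cdot a)u .
\end{equation}
These maps move $\psi'$ on $a^\perp$ in steps of size $O(\psi'(a))$, and those with $u\in\Z a$ then adjust the last coordinate in such steps. So the closure of $\Delta\psi$ contains every functional vanishing at $a$. As $a$ varies, these functionals are dense.
\end{proof}

\paragraph{\bf Changing one cylinder.}

\begin{lem}\label{lem:change}
Let $(a,b)$ be $(a_1,a_2)$ or $(a_2,a_1)$. There are $c\in\Gam(N)_a\,b$ with $b\cdot c\neq0$, a multiple $N'$ of $N$, and bounded open intervals $I_b,I_c\not\ni0$ with the following property for all small $\lambda>0$. Suppose that $\rho(a,b)\in\lambda I_b$, that $\rho(a,c)\in\lambda I_c$, and that $\rho(a,\cdot)$ has dense image on $\{a,b,c\}^\perp$. Then the leaves $s_{a,b+jN'a}(\phi)$ and $s_{a,c+jN'a}(\phi)$, $j\in\Z$, are all equal.
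\end{lem}

\begin{proof}
Bubble only the cylinder with core $b$, with parameters in the region of Proposition \ref{prop:pair}. Make its area large, and more than half of the total. This gives a small open set $B$ of marked forms $X'$ of genus $g-1$ with a chosen sector. Let $H'=H_1(X';\Z)\subset H$. Let $\zeta=e^{\mp i\pi/4}$ be the central direction allowed for $\phi(a)$. Bubbling a tall cylinder with core period $\tau\zeta$ on $X'\in B$ gives a form at which $s=\ell$, for all small $\tau>0$.

Let $A_t\in\SL(2,\R)$ contract $\zeta$ and expand the vertical direction. By Poincar\'e recurrence on a finite cover of the stratum, there are a large $t$ and $\gam\in\Sp(H')\cap\Gam(N)$ such that $B'=B\cap A_t^{-1}\gam B$ is nonempty. Put $c=\gam b$. A form in $B'$ has non-parallel cylinders with cores $b$ and $c$, each covering more than half of it. They cross, so $b\cdot c\neq0$. Bubbling commutes with $A_t$. Therefore $s_{a,b}=s_{a,c}$ at the periods of the forms obtained from $B'$, when $\tau$ is small and the new cylinder is tall.

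Rotate $\zeta$ to $1$. The periods of $B'$ contain a product $B_1+iB_2$ of open subsets of $\Hom(H',\R)$. Fix a very small $\tau$, and apply $\operatorname{diag}(1/\tau,\lambda)$. For small $\lambda$, we find that $s_{a,b}(\phi)=s_{a,c}(\phi)$ whenever
\[
\phi(a)=1,\qquad \Area(\phi)=1,\qquad \re\phi|_{H'}\in\tau^{-1}B_1,\qquad \im\phi|_{H'}\in\lambda B_2 .
\]
The condition on the height holds automatically, since before rescaling the height is about $1/\lambda$. With this normalization, $\im\phi=\rho(a,\cdot)$.

Let $E=H'\cap\{b,c\}^\perp$ and $N'=N|b\cdot c|$. Shrink $B_2$ to a product $I_b\times I_c\times B_E$, using the values on $b$, $c$ and $E$ as coordinates. The set where the two sections agree is invariant under $\Gam(N)_{a,b,c}$. By Lemma \ref{lem:sieve}, this group moves $\im\phi|_E$ into $\lambda B_E$. The maps \eqref{eq:heis} with $u\in NE$ then translate $\re\phi|_E$ by a fixed lattice, while $\tau^{-1}B_1$ contains a very large ball. So under the hypotheses of the lemma, the sections agree provided that $\re\phi(b)$ and $\re\phi(c)$ lie in two fixed intervals of length $3N'$.

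The maps \eqref{eq:heis} with $u\in N(\Z b+\Z c)$ take $(b,c)$ to every pair $(b+jN'a,c+j'N'a)$, so the same holds for these pairs. A horizontal shear in $G$ puts the real periods of any two consecutive vectors $b+jN'a$ in the first interval, and some $c+j'N'a$ then has real period in the second. The same is true with $b$ and $c$ exchanged. Hence all the leaves are equal.
\end{proof}

\paragraph{\bf Graphs of homology classes.} Let $E$ be a unimodular symplectic lattice, $\Delta\subset\Sp(E)$ a congruence subgroup, and $x_0,x_1\in E$ independent. Form the bipartite graph with vertex set $\Delta x_0\sqcup\Delta x_1$ and edge set $\Delta(x_0,x_1)$. By (F), the component of the edge $(x_0,x_1)$ is preserved by a congruence subgroup. We use this graph together with a homomorphism $\psi:E\to\C$, in two settings.
\begin{itemize}
\item[(R)] The rank of $E$ is at least $4$, $\psi(E)$ is a dense subgroup of $\R$, and $x_0\cdot x_1\neq0$.
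\item[(C)] $E=H$, $\psi\in\cP'$, and $x_0\cdot x_1=0$.
\end{itemize}
The neighbors of a vertex $x$ are Zariski dense in an affine hyperplane. Their linear span $S(x)$ is $E_\Q$ in setting (R) and $x^\perp$ in setting (C). A property holds for a \emph{general} neighbor of $x$ if it holds outside finitely many linear subspaces, none containing $S(x)$.

Let $\Lam$ be the identity component of $\overline{\psi(E)}$. A set of vectors is \emph{free} if the image under $\psi$ of its orthogonal complement has closure containing $\Lam$.

\begin{lem}\label{lem:free}
The non-free vectors lie in a proper subspace. If $x$ is free, the $x'$ for which $\{x,x'\}$ is not free lie in a proper subspace $B_x\ni x$, and $B_x\neq z^\perp$ whenever $\psi(z)\neq0$.
\end{lem}

\begin{proof}
Let $E'$ be $E$ or $x^\perp$. Let $F\subset\Hom(E',\Q)$ be the annihilator of the kernel of $\psi|_{E'}$. Call $\xi\in\Hom(E',\Q)$ bad if $\overline{\psi(\ker\xi)}\not\supset\Lam$. A bad $\xi$ lies in $F$, since otherwise $\psi(\ker\xi)$ has finite index in $\psi(E')$.

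If $\Lam$ is a line and a bad $\xi$ exists, then $\psi(E')\cap\Lam$ has rank $2$. So $\dim F=2$ in setting (R), and $\dim F\leq3$ in setting (C).

If $\Lam=\C$ and $\xi$ is bad, some nonzero real combination $y$ of $\re\psi$ and $\im\psi$ is rational on $\ker\xi$. The smallest rational subspace whose real span contains $y$ is then a plane containing $\xi$. If all such $y$ are proportional, all bad $\xi$ lie in one plane, of codimension at least $3$. Otherwise $\dim F\leq4$.

In every case the bad $\xi$ lie in a proper subspace, which is a hyperplane only if it equals $F$. Both claims follow.
\end{proof}

Let $\cB$ be a finite union of proper subspaces that contains the non-free vectors and $\ker\psi$. In setting (R) we take exactly these vectors; by the last proof, they do form a union of subspaces. In setting (C) we also include $\psi^{-1}(\Lam)$ if $\Lam$ is a line, and then add the line $B^\perp$ for each hyperplane $B$ in the union. Six subspaces suffice. Vertices outside $\cB$ are \emph{good}. A general neighbor of a good vertex is good, and forms a free pair with it.

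\begin{lem}\label{lem:graph}
Let $x,z$ be adjacent good vertices, and let $O$ be a nonempty open subset of $\psi(z)+\Lam$.
\begin{enumerate}
\item There are neighbors $z'$ of $x$ with $\psi(z')\in O$ outside any finite union of subspaces not containing $S(x)$.
\item For a general neighbor $x'$ of $z$, there is a good common neighbor $z'$ of $x$ and $x'$ with $\psi(z')\in O$, such that $\{x,z'\}$ and $\{x',z'\}$ are free.
\end{enumerate}
Moreover, two good vertices in the same component are joined by a path of good vertices.
\end{lem}

\begin{proof}
A general neighbor $x'$ of $z$ is good and satisfies $x\cdot x'\neq0$ and $z\notin\Q x+\Q x'$. By Lemma \ref{lem:free}, $\{x,x'\}$ is also free. Apply Lemma \ref{lem:sieve} to $E'=\{x,x'\}^\perp$ and the orthogonal projection of $z$ to $E'_\Q$. It gives common neighbors $z'\in\Delta_{x,x'}z$ with $\psi(z')\in O$. They can be chosen to avoid any finitely many subspaces that do not contain the linear span $T$ of $z+E_0'$.

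Here $T=(x-x')^\perp$ in setting (R), and $T=E'_\Q$ in setting (C). It is a hyperplane in both $S(x)$ and $S(x')$, and contains neither $x$ nor $x'$. So $T$ lies in neither $B_x$ nor $B_{x'}$. A fixed subspace not containing $S(x)$ contains $T$ only for $x'$ in one plane. This proves (1) and (2).

For the last claim, let $x,z,x''$ be consecutive vertices of any path. Replace them by $x,z,x',z,x''$, where $x'$ is a general neighbor of $z$. Move each copy of $z$ by the stabilizer of its two neighbors. Its orbit is Zariski dense in an affine space spanning the corresponding $T$. So the three new vertices can avoid any finitely many subspaces that contain none of $S(x)$, $S(z)$, $S(x'')$. In this way, first remove from the path all vertices on the lines $B^\perp$, and then all other vertices in $\cB$.
\end{proof}

\paragraph{\bf Independence of the pair.} Choose a value of $\lambda$ for each of the two cases of Lemma \ref{lem:change}, so that both conditions $\rho(a,b)\in\lambda I_b$ hold when $\rho(a_1,a_2)$ lies in some open interval $J\subset(0,\rho_0)$. We may take $J$ as close to $0$ as we wish.

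\begin{lem}\label{lem:one}
There is a multiple $N_1$ of $N$ with the following property, for $(a,b)=(a_1,a_2)$ and for $(a,b)=(a_2,a_1)$. The leaf $s_{a,b'}(\phi)$ is the same for all $b'\in\Gam(N_1)_a\,b$ such that $\rho(a,b')\in\lambda I_b$ and $\rho(a,\cdot)$ has dense image on $\{a,b'\}^\perp$.
\end{lem}

\begin{proof}
Use setting (R), with $E=a^\perp/\Z a$, $\psi=\rho(a,\cdot)$, the edge $(b,c)$, and the image $\Delta$ of $\Gam(N')_a$. Call a good vertex \emph{admissible} if its $\psi$-value lies in $\lambda I_b$ or $\lambda I_c$, according to its type. Every admissible vertex lies on a free edge with admissible ends, by Lemma \ref{lem:graph}(1). So by Lemma \ref{lem:change}, an admissible vertex $x$ has a well-defined leaf $s_x=s_{a,x}(\phi)$, and $s_x=s_z$ across such edges.

Let $z$ be good, and let $x,x''$ be admissible neighbors of $z$. Choose a third admissible neighbor $x'$ that is general with respect to both. Lemma \ref{lem:graph}(2) gives $s_x=s_{x'}=s_{x''}$. Call this leaf $f(z)$. It equals $s_z$ if $z$ is admissible.

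If $x,z$ are any adjacent good vertices, choose admissible $x'$ and $z'$ as in Lemma \ref{lem:graph}(2). Then $f(z)=s_{x'}=s_{z'}=f(x)$. So $f$ is constant on the good vertices of each component. The component of $b$ contains its orbit under a congruence subgroup that does not depend on $\phi$.
\end{proof}

\begin{prop}\label{prop:section}
There is a section $\sigma$ of $\cL(m',m)$ over $\cP'$, equivariant under $G$ and a finite-index subgroup $\Gam_0\subset\Sp(H)$, that agrees with $s$ on $O\cap\cP'$ for some nonempty open set $O\subset\cP$.
\end{prop}

\begin{proof}
For $\phi\in\cP'$, use setting (C), with $\psi=\phi$, $\Delta=\Gam(N_1)$, and the component of the edge $(a_1,a_2)$. Let $\Gam_0$ be the stabilizer of this component. Call an edge $(a,b)$ \emph{admissible} if it is free, its ends are good, and $\rho(a,b)\in J$.

If $a$ is good, the function $q\mapsto\im(\overline{\phi(a)}q)$ is nonconstant on $\Lam$. So every good vertex lies on an admissible edge, by Lemma \ref{lem:graph}(1). By Lemma \ref{lem:one}, all admissible edges at a vertex $x$ give the same leaf $f(x)$.

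Let $(a,b)$ be any edge with good ends, and put $A=(\phi(a)+\Lam)\sm\{0\}$. Each $p\in A$ has a neighborhood $O_p\subset A$ for which there is a nonempty open set $O'\subset\phi(b)+\Lam$ such that every pair of periods in $O_p\times O'$ has $\rho\in J$. Let $a',a''$ be good neighbors of $b$ with periods in $O_p$. Choose a third such neighbor, general with respect to both. Lemma \ref{lem:graph}(2) joins it to each of them by two admissible edges. So $f(a')=f(a'')$.

The periods of good neighbors of $b$ are dense in the connected set $A$. Hence $f$ is constant on all good neighbors with periods in $A$. One of them is joined to $b$ by an admissible edge, so $f(a)=f(b)$.

By Lemma \ref{lem:graph}, $f$ is constant on the good vertices. Define $\sigma(\phi)$ to be its value. Enlarging $\cB$ does not change this value, so it does not depend on $\cB$, and $\sigma$ is equivariant.

To find $O$, choose $\phi_0$ with $\rho(a_1,a_2)\in J$ whose real coordinates are algebraically independent. For $\phi_0$ all vertices are good and all edges are free. Let $k>14g$. Choose $k$ vertices $a$ in general position, and for each of them $k$ admissible edges $(a,b)$ with the $b$ in general position in $a^\perp$. There is a neighborhood $O$ of $\phi_0$ on which all these $s_{a,b}$ agree with $s$ and all these $\rho(a,b)$ lie in $J$. Let $\phi\in O\cap\cP'$. One of the chosen $a$ avoids the six subspaces of $\cB$, and one of its chosen neighbors avoids $\cB\cup B_a$. This edge is admissible for $\phi$, so $\sigma(\phi)=s(\phi)$.
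\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
It is enough to work with labelled zeros. Let $m$ be the smallest part of $\kap$, and choose $\cC_0$ so that its splittings lie in $\cC$. Push $\sigma$ forward to $\cL(\kap)$ by splitting the zero of order $m'$. We may assume that $\Gam_0$ is normal.

Let $\cU\subset\cL(\kap)$ be the set of leaves having a neighborhood in which every leaf over $\cP'$ is a value of $\sigma$. It is open, nonempty and $G$-invariant. If $\cU$ meets $\gam\cU$, with $\gam\in\Sp(H)$, then $\sigma$ and $\gam\sigma$ agree on a nonempty relatively open subset of $\cP'$. By (E) they agree everywhere, so $\gam\cU=\cU$.

The union of the translates of $\cU$ corresponds to the complement of a proper closed $G$-invariant set $\cE$ in the labelled stratum component. By (A), the preimage $\widetilde\cC^\circ\subset\widetilde\cC$ of this complement is connected. So it lies in a single translate of $\cU$, and contains at most one leaf over each $\phi\in\cP'$.

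The periods of $\widetilde\cC^\circ$ form an open set invariant under $G$ and the monodromy group. By (D) and (E), this set contains $\cP'$. By uniqueness and (E), the translates of the leaf over $\phi$ under these groups meet every open subset of $\widetilde\cC^\circ$. So this leaf is generic. Leaves in $\cE$ are not.
\end{proof}

\section{Exceptional leaves}\label{sec:exc}

By Theorem \ref{thm:generic}, the generic leaves in $\cC(\phi)$ correspond to the $\Gam_\cC$-orbits on $\Sp(H)\cdot\phi$. It remains to decide when there are other leaves. \\

\paragraph{\bf Merging zeros.}

\begin{lem}\label{lem:merge}
If $\phi$ is injective, every leaf with periods $\phi$ arises from a form with a single zero by repeatedly splitting one zero into two.
\end{lem}

\begin{proof}
We claim that any form with at least two zeros has a saddle connection joining distinct zeros that is homologous to no other saddle connection. Two homologous saddle connections joining distinct zeros cut the surface into two pieces. If such pairs exist, choose a piece $\Sigma$ with the fewest triangles in a triangulation, and rotate so that its boundary is horizontal. A triangle of $\Sigma$ along the boundary has a non-horizontal side $\del$ joining distinct zeros.

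Suppose $\del'\neq\del$ is homologous to $\del$. The real form equal to $\im\om$ outside $\Sigma$ and to $0$ inside is closed. Its integral over $\del$ vanishes, so its integral over $\del'$ does too. Hence $\del'\subset\Sigma$. Then $\del\cup\del'$ cuts off a piece smaller than $\Sigma$, a contradiction. This proves the claim.

Choose a form in the leaf with generic relative periods, and let $\del$ be as in the claim. Any saddle connection parallel to $\del$ has the same endpoints and holonomy, so it is homologous to $\del$ by injectivity. Thus there is no other, and $\del$ can be collapsed along the leaf to give a form of the same genus with one zero fewer. Repeat.
\end{proof}

\paragraph{\bf Injective periods.}

\begin{prop}\label{prop:prim}
No leaf with injective periods is exceptional. Consequently, $W\neq0$ for every proper saturated invariant subvariety.
\end{prop}

\begin{proof}
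If $W=0$, then $V$ is annihilated by no nonzero rational homology class, so almost every form in the subvariety has injective periods. Thus the second claim follows from the first.

Suppose the first claim fails. Splitting a zero takes generic leaves to generic leaves. So by Lemma \ref{lem:merge}, there is a form in $\Om\cM_g(2g-2)$ with injective periods whose splitting of some type $(m',m)$, with $m,m'\geq1$, lies in a proper saturated subvariety $\cM$. Let $\cF\subset\Om\cM_g(2g-2)$ be the closed invariant set of all forms whose splitting lies in $\cM$. Let $\cM_0$ be an irreducible component of $\cF$ containing our form, and apply (B) to $\cM_0$. Put $e=[\kk:\Q]$. Injectivity gives $W=0$, so $g=er$. Since $\cF$ has no interior, $e\geq2$.

\smallskip
\emph{Step 1: a form with $g$ cylinders.} Take $X\in\cM_0$ horizontally periodic with at least $r$ classes. As $X$ has one zero, the cores $a_i$ of its horizontal cylinders are independent, and there are at most $g$ of them. The cylinder twists tangent to $\cM_0$ form an isotropic subspace of $V$. So there are exactly $r$ classes, and their shears span this subspace. The orbit closure of the shear of one class is therefore a circle. Hence the moduli in a class are proportional to positive rationals $\mu_i$.

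Let $c_i$ be the circumferences. The shear of the class containing $a_j$ is dual to $\sum_i\mu_i(c_i/c_j)a_i$, summed over that class. Its $e$ Galois conjugates lie in distinct summands $V^\sigma$, so they are independent. Therefore each class has exactly $e$ cylinders, and there are $g$ in all.

Perturb the real periods of $X$ within $\cM_0$, so that $X$ is a smooth point of $\cF$ and $c_1,\dots,c_g$ are independent over $\Q$. The circumferences in the class of $a_i$ then form a $\Q$-basis of $\kk c_i$.

\smallskip
\emph{Step 2: an algebraic curve.} Cut the cylinders along their cores and extend the halves to infinity. We obtain a differential $\om=\sum c_i\al_i$ on $\mathbb P^1$ with one zero $Z$, where
\[
\al_i=\frac1{2\pi \sqrt{-1}}\,d\log\frac{x-x_i}{x-x_i'} .
\]
Consider the differentials of this shape, with the same $c_i$ and with two zeros $P,Q$ of orders $m',m$. They form a smooth algebraic curve in the moduli space of spheres with $2g+2$ marked points. Let $\cZ$ be the component containing the splittings of $Z$. Let $F_{ij}$, for $i\neq j$, be the cross-ratio $\exp\big(2\pi\sqrt{-1}\int_{x_j'}^{x_j}\al_i\big)$. It is a regular function on $\cZ$ without zeros.

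A small loop around a puncture of $\cZ$ acts by a product of Dehn twists about the curves pinched in the stable limit. After the cylinders are reglued, each such curve has a class $\gam=\sum\eps_ia_i$ with $\eps_i\in\{0,\pm1\}$.

At most one of these classes is nonzero. Indeed, if $\gam\neq0$, then $c(\gam)=\sum\eps_ic_i\neq0$. So the limit differential has a simple pole at that node, and the curve is a closed geodesic on nearby surfaces. Two such geodesics would cut the sphere into three pieces. One piece would contain no zero and would be a flat cylinder, contrary to stability.

So each puncture has a vector $\eps$, possibly zero. The order of $F_{ij}$ there is $\nu\eps_i\eps_j$, where the integer $\nu\neq0$ is, up to a fixed sign, the exponent of the twist about $\gam$.

\smallskip
\emph{Step 3: the vectors $\eps$.} Stretch $X$ vertically until its cylinders are very tall. A loop in $\cZ$ around a puncture then lifts to a path in the leaf of the splitting of $X$, by adjusting the gluings of the cylinders to keep the periods fixed. The path ends at the same surface, except that the $i$th cylinder is twisted by $\pm\nu\eps_ic(\gam)$. Repeating the loop shows that twisting $X$ by any multiple of
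\[
\big(\nu\eps_ic(\gam)/c_i\big)_i\in(\R/\Z)^g
\]
stays in $\cF$. Near $X$, the twists that stay in $\cF$ are the shears of classes. So a nonzero multiple of this vector lies in the torus that these shears generate. That is,
\begin{equation}\label{eq:twist}
c(\gam)\Big(\frac{\eps_i}{\mu_ic_i}-\frac{\eps_j}{\mu_jc_j}\Big)\in\Q
\qquad\text{whenever $a_i,a_j$ are in one class.}
\end{equation}

Suppose $\eps_i\neq0$, and take $j\neq i$ in the same class. The bracket in \eqref{eq:twist} is nonzero, so $c(\gam)\in\kk c_i$. By independence of the circumferences, $\eps$ is supported in that class. If moreover $\eps_j=0$, then $c(\gam)\in\Q c_i$, and $\eps$ is supported at $i$ alone. Thus the support of $\eps$ is empty, a single index, or a full class.

If $r\geq2$, it follows that $F_{ij}$ has no zeros or poles when $i,j$ are in different classes. So such an $F_{ij}$ is constant.

If $r=1$, let $\eps,\eps'$ both have full support. Since $g\geq3$, after replacing $\eps'$ by $\pm\eps'$ they agree at two indices. Then \eqref{eq:twist} gives $c(\gam')\in\Q c(\gam)$, so $\eps'=\eps$. Hence there are signs $\eps_i$ such that the functions $F_{ij}^{\eps_i\eps_j}$ all have the same divisor. In other words,
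\begin{equation}\label{eq:same}
\eps_i\eps_j\,d\log F_{ij}\quad\text{does not depend on the pair } i\neq j .
\end{equation}

\smallskip
\emph{Step 4: the collision.} Moving $Q$ relative to $P$ is a Schiffer variation, which pairs with a quadratic differential $q$ by a constant multiple of $\Res_Q(q/\om)$ \cite{McM1}. The differential of $\log F_{ij}$ is a constant multiple of $\al_i\al_j$. So along $\cZ$, the derivative of $\log F_{ij}$ equals $\Res_Q(\al_i\al_j/\om)$, up to a nonzero factor independent of $i,j$.

Near the collision, $\om=(x-P)^{m'}(x-Q)^mu(x)\,dx$ with $u(Z)\neq0$. Let $\xi_i$ be the value of $\al_i/dx$ at $Z$. It is nonzero, since $\al_i$ has no zeros. As $P,Q\to Z$,
\[
(Q-P)^{m+m'-1}\Res_Q\frac{\al_i\al_j}{\om}\longrightarrow(-1)^{m-1}\binom{m+m'-2}{m-1}\frac{\xi_i\xi_j}{u(Z)}\neq0 .
\]
So no $F_{ij}$ is constant, and $r=1$. By \eqref{eq:same}, the products $\eps_i\eps_j\xi_i\xi_j$ with $i\neq j$ are all equal. Since $g\geq3$, the numbers $\eps_i\xi_i$ are all equal. But $\om$ vanishes at $Z$, so $\sum c_i\xi_i=0$. This gives $\sum\eps_ic_i=0$, contradicting the independence of the $c_i$.
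\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:count}]
In both cases the periods have rank at least $3$, so $\phi\in\cP'$. Suppose that a leaf in $\cC(\phi)$ lies in a proper saturated subvariety $\cM$. The homology classes dual to $W$ form a rational symplectic subspace on which $\phi$ vanishes. In case (1) this forces $W=0$, contrary to Proposition \ref{prop:prim}.

Consider case (2). Cylinder directions on any form are dense \cite{Mas}. If $\kk\neq\Q$, each of them contains two incommensurable periods, by (C). So $\kk=\Q$. Then $2r$ is at least the rank of $\Per(\phi)$, and $r\geq g/2+1$. By \cite[Theorem 1.1]{AW1}, a proper invariant subvariety of such rank is a locus of holonomy double covers of quadratic differentials. The covering involution acts by $-1$ on its tangent space, and therefore on the space $\C^n/\C$ of relative motions of the zeros. This forces $n=2$ with the zeros exchanged, so $\kap=(g-1,g-1)$, a contradiction.

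Thus all leaves in $\cC(\phi)$ are generic, and Theorem \ref{thm:generic} gives the bijection. An injective $\phi$ has trivial stabilizer in $\Sp(H)$. The remaining statements follow from (D).
\end{proof}

\paragraph{\bf Simple zeros.}

\begin{prop}\label{prop:cover}
If $1\in\kap$, every form on an exceptional leaf with non-discrete periods is a ramified cover of a form of genus at least $2$.
\end{prop}

\begin{proof}
Let $(X,\om)$ be such a form, lying in a proper saturated subvariety $\cM$. There is a flat orthogonal splitting $H^1=V_1\oplus V_2$ over $\cM$, compatible with the Hodge decomposition, in which each summand contains a holomorphic form not proportional to $\om$. If $r\geq2$, take $V_1=V$. If $r=1$, then $\kk\neq\Q$ because the periods are not discrete. We take for $V_1$ another conjugate of $V$, and use $g\geq3$.

Let $Q$ be a simple zero, with a coordinate $x$ in which $\om=d(x^2)$. The canonical system has no base point. So after renumbering, $V_1$ contains a holomorphic form $\al$ with $\al(Q)\neq0$. Choose a holomorphic form $\beta\in V_2$ not proportional to $\om$, and write $\beta=dB$ near $Q$, with $B=\sum b_jx^j$.

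Let $X_t$ be obtained by replacing a disc around $Q$ with a disc with coordinate $y$, where $x=y(1+t/y^2)^{1/2}$ near the boundary. This is a path in the leaf. So $\al$ extends to a continuous family of holomorphic forms $\al_t$ on $X_t$ with classes in $V_1$. The cup product of $[\beta]$ and $[\al_t]$ vanishes. Both forms are holomorphic outside the disc, so Stokes' theorem gives
\begin{equation}\label{eq:cup}
\oint B\big(y(1+t/y^2)^{1/2}\big)\,\al_t=0
\end{equation}
for all small $t$, the integral being over the boundary of the disc.

The even powers of $x$ are holomorphic in $y$ and contribute nothing. If there were a least odd $l$ with $b_l\neq0$, the left side of \eqref{eq:cup} would be asymptotic to
\[
2\pi i\,b_l\,\frac{\al}{dx}(Q)\binom{l/2}{(l+1)/2}\,t^{(l+1)/2}\neq0 .
\]
So $B$ is even.

The nonconstant function $f=\beta/\om$ and the function $f'=df/\om$ are therefore even in $x$. They generate the function field of a curve $Y$, and the map $X\to Y$ is ramified at $Q$. The form $\om=df/f'$ is pulled back from $Y$. Its periods are not discrete, so $Y$ has genus at least $2$.
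\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
The stratum is connected \cite{KZ} and $\Gam_\cC=\Sp(H)$, so $\cC(\phi)$ has exactly one generic leaf. By Proposition \ref{prop:cover}, this leaf contains every form in $\cC(\phi)$ that is not a cover. The space $\cC(\phi)$ is disconnected exactly when it also contains an exceptional leaf.

Suppose it does. Choose a form on that leaf for which no path between distinct zeros has period in $\Q\Per(\phi)$. It is a ramified cover, of some degree $d$, of a form $(Y,\eta)$ of genus $h\geq2$. The periods of $\eta$ lie in $\Q\Per(\phi)$, so distinct zeros have distinct images. Hence the cover is totally ramified over each zero of $\eta$, and every other zero has $m_j+1\leq d$. This gives (1). Total ramification makes the map on homology surjective, which gives (2). By Riemann--Hurwitz, $2h\leq g$, so $\Per(\phi)$ has rank at most $g$. By (1), some $m_j+1$ is composite.

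Conversely, assume (1) and (2). The class induced on $H_1(S_h;\Z)$ is positive and has non-discrete periods. By \cite{BJJP}, it is realized by a form $(Y,\eta)$ with zeros of orders $(m_j+1)/d-1$, for $m_j\geq d$. Prescribe a $d$-cycle over each of these zeros. For each $m_j<d$, prescribe a single $(m_j+1)$-cycle over a further point. The total branching is $2g-2-d(2h-2)$, which is even. Over a base of positive genus, this suffices for a connected cover $X\to Y$ with this branching to exist \cite{Hus}. The pullback of $\eta$ lies in $\cC$.

This cover and the map in (2) give two primitive embeddings of $H^1(S_h;\Z)$ in a unimodular symplectic lattice of rank $2g$, each multiplying the form by $d$. By Witt's theorem over $\Q$ and the rings $\Z_p$, and strong approximation, they differ by a symplectic isomorphism. So $X\in\cC(\phi)$. Deforming $Y$ and the branch points moves all zeros of $X$ independently. Thus $X$ lies in a proper saturated invariant subvariety of covers, and its leaf is exceptional.
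\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
We have shown that the leaf is generic. Its lifts to $\widetilde\cC^\circ$ are the unique leaves there over the classes in one orbit of the monodromy group. By (E), this orbit is dense among classes of the same area. So the lifts meet every open set of forms of that area.
\end{proof}

\end{document}
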